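\documentclass[preprint,a4paper,11pt]{elsarticle}
\usepackage{fullpage}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newdefinition{observation}[theorem]{Observation}
\newdefinition{claim}[theorem]{Claim}
\newproof{proof}{Proof}
\newcommand{\localqed}{\hfill$\diamond$}

\begin{document}

\title{Maximum Bipartite Matching in Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a maximum matching of an $n$-vertex bipartite graph can be found
in polynomial time with $\mathrm{o}(n)$ bits of working memory.
For every fixed $\eps \in (0,1)$, our deterministic algorithm takes
$n^{\Order(1/\eps)}$ time and $\Order(n/\log^{1-\eps} n)$ bits.
\end{abstract}

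\begin{keyword}
bipartite matching, disjoint paths, space-efficient algorithm
\end{keyword}

\maketitle

\section{Introduction}

A \emph{matching} in a graph is a set of edges no two of which share an endpoint,
and it is \emph{maximum} if no matching has more edges.
In the path $abcd$, for instance, the matching $\{bc\}$ cannot be extended,
yet only $\{ab, cd\}$ is maximum.
Finding a maximum matching in a bipartite graph is one of the basic tasks of
combinatorial optimization (see \cite{LP86,AMO93}).
On a graph with $n$ vertices, the augmenting path method takes polynomial time and
$\Order(n \log n)$ bits of space.
Chatterjee et al.~\cite{CGGRT26} recently placed the problem in NC.
Polylogarithmic space therefore suffices as well,
but the resulting algorithm takes quasipolynomial time.

Much less is known when time and space are bounded together.
Barnes et al.~\cite{BBRS98} solved directed reachability, which amounts to finding
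a single augmenting path, in polynomial time with $n/2^{\Omega(\sqrt{\log n})}$ bits.
Kiyomi, Horiyama, and Otachi~\cite{KHO21} obtained such a bound for longest common
subsequences, and Chakraborty, Datta, and Shandilya~\cite{CDS26} for weighted distances.
Perfect matchings in \emph{planar} bipartite graphs can also be found in polynomial time
and sublinear space~\cite{CT15,CDS26}.
For arbitrary bipartite graphs, Agarwala and Mertz~\cite{AM25} describe the time-space
complexity of matching as a longstanding open question.
They point out that no polynomial-time algorithm with sublinear space is known,
even a randomized or nondeterministic one.
Their own algorithm and its extension to general graphs~\cite{CDKMS26} need only
logarithmic free space, but they borrow a catalytic memory of polynomial size.

In this paper, we break the linear space barrier for all bipartite graphs,
with no additional resource.
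The saving is nearly a logarithmic factor.
We do not reach the bound $n^{1-\Omega(1)}$ hoped for in \cite{AM25},
which is unknown already for reachability.
\begin{theorem}
\label{thm:main}
For every fixed $\eps \in (0,1)$, a maximum matching of a bipartite graph with $n$ vertices
can be computed deterministically in $n^{\Order(1/\eps)}$ time with
$\Order(n/\log^{1-\eps} n)$ bits of space.
\end{theorem}

\section{The algorithm}

Our machine is a RAM with read-only input and write-only output,
and its space is the number of bits in its working memory.
The vertices are numbered $1,\dots,n$, and $n$ is assumed to exceed a suitable constant.
We write $\log$ for the binary logarithm, $\ln$ for the natural one,
and $[a]^{+}$ for $\max\{a,0\}$.

All algorithms below are deterministic.
The output of one of them can thus serve as an \emph{oracle} for another without being stored,
since we can rerun the former at every query.
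The space bounds then add up and the time bounds multiply.
In particular, nesting a constant number of polynomial-time algorithms keeps the time polynomial.

Let $D$ be a directed graph and let $S, T \subseteq V(D)$.
An \emph{$S$--$T$ linkage} is a subgraph formed by vertex-disjoint paths,
each starting in $S$ and ending in $T$. A path may be a single vertex.
A linkage is \emph{shortest} if no $S$--$T$ linkage with the same number of paths has
fewer vertices. It is \emph{optimal} if it is shortest and has the maximum number of paths.
To output a linkage means to list its vertices and arcs.

Let $G = (V,E)$ be the input graph, with sides $U$ and $W$,
and let $\nu$ be the size of its maximum matchings.
(If the sides are not given, Lemma~\ref{lem:distance} below recovers them from
the parities of distances.)
The following is the usual augmenting path argument~\cite{HK73}.
\begin{observation}[Folklore]
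\label{obs:augment}
Let $M$ be a matching of $G$.
Orient the edges of $M$ from $W$ to $U$ and the other edges from $U$ to $W$.
Let $S \subseteq U$ and $T \subseteq W$ be the sets of unmatched vertices.
Then an optimal $S$--$T$ linkage has $\nu - |M|$ paths,
and the symmetric difference of its edge set and $M$ is a maximum matching.
\end{observation}

Let us outline the approach.
Savitch's algorithm~\cite{Savitch70} recursively guesses the middle vertex of a path.
The key idea of Kiyomi et al.~\cite{KHO21}, which is also present in the short-path routine
of \cite{BBRS98}, is to guess only a \emph{block} containing that vertex
and to pass around vectors indexed by one block.
With $q$ blocks, a recursion of depth $R$ stores about $Rn/q$ numbers,
and it has polynomial size as long as $R \log q = \Order(\log n)$.

We apply this kind of recursion to an iterative method for matching, guessing for each vertex
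only the block of its partner.
This yields an oracle for a matching that is short of the maximum by at most
$k = n/\log^{1-\mathrm{o}(1)} n$ edges (Lemma~\ref{lem:approx}).
The missing augmenting paths may still cover a constant fraction of the vertices.
We can neither store them nor add one more layer of oracles for each of them.
To get around this, we show that a shortest linkage can be cut at a few vertex sets of size
at most $k$ so that the pieces, when recomputed \emph{independently} in the whole graph,
never collide. It is then enough to remember the cuts (Lemma~\ref{lem:linkage}).

To locate the cuts we need shortest paths with negative weights.
Let $\sigma(n) = n \log^{2} n/2^{\sqrt{\log n}}$.
Up to the exact form of $\sigma$, the next lemma is due to Chakraborty et al.~\cite{CDS26}.
For completeness, we derive it from the recursion of \cite{KHO21}
and a standard hitting set argument (see, e.g., \cite{Zwick02}).
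\begin{lemma}
\label{lem:distance}
Suppose that an oracle gives an $n$-vertex directed graph with integer arc weights of
$\Order(\log n)$ bits and no negative cycle.
In polynomial time and $\Order(\sigma(n))$ bits of space, we can find a shortest path
between two given vertices $s$ and $t$ or report that there is none.
\end{lemma}
\begin{proof}
Replace each weight $w$ by $nw+1$.
Now every cycle is positive, a shortest path is also shortest for the old weights,
and the weight of a path modulo $n$ is its number of arcs.
Let $d_{j}(u,v)$ be the minimum weight of a $u$--$v$ walk with at most $j$ arcs.

Set $h = \lceil \sqrt{\log n} \rceil$ and $p = 2^{h}$,
and split the vertices evenly into $p$ blocks.
Given $j \le 2p$, two blocks, and a vector $\ell$ indexed by the first block,
we compute $\min_{u} (\ell(u) + d_{j}(u,v))$ for all $v$ in the second block as follows.
If $j \le 1$, we scan the arcs.
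Otherwise, for each choice of a middle block we make two successive recursive calls with
$\lfloor j/2 \rfloor$ and $\lceil j/2 \rceil$, and we keep the entrywise minimum of the results.
The recursion has depth at most $h+1$ and size $\Order((2p)^{h+1}) = n^{\Order(1)}$,
and each call stores $\Order((n/p) \log n)$ bits.

Using these values, we can trace arc by arc a fixed $u$--$v$ walk $P_{uv}$
attaining $d_{p}(u,v)$ whenever this value is finite.
It is a path since cycles are positive.
Consider those $P_{uv}$ that have exactly $p$ arcs.
We hit all of them with a set $H$ by repeatedly picking a vertex that lies on the most paths
not yet hit. Each pick removes at least a $p/n$ fraction of the remaining paths,
so $|H| = \Order((n/p) \log n)$.

Cut a shortest $s$--$t$ path into pieces of $p$ arcs and a shorter remainder.
A piece from $u$ to $v$ has the same weight as $P_{uv}$, and hence $P_{uv}$ has $p$ arcs.
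Replacing each piece by its $P_{uv}$ gives a shortest walk that visits $H \cup \{s,t\}$
at least once every $2p$ arcs.
Thus the Bellman--Ford algorithm on $H \cup \{s,t\}$ with the weights $d_{2p}$
finds the distance, storing $\Order(\sigma(n))$ bits.
With distances available, a shortest path is again traced arc by arc.
\qed
\end{proof}

We turn to the first of the two main lemmas.
Recomputing a path between stored points goes back to Hirschberg~\cite{Hirschberg75},
and Kammer et al.~\cite{KMS19} use a related storage scheme, with a linear number of bits,
for disjoint paths. The point here is the choice of the cuts.
\begin{lemma}
\label{lem:linkage}
Fix $\eps \in (0,1)$.
Suppose that an oracle gives an $n$-vertex directed graph $D$ and sets $S, T \subseteq V(D)$,
and that no $S$--$T$ linkage has more than $k$ paths, where $k \in \{1,\dots,n\}$ is given.
Then an optimal $S$--$T$ linkage can be computed in $n^{\Order(1/\eps)}$ time with
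$\Order(k^{1-\eps} n^{\eps} + k \log\log n + \sigma(n))$ bits of space.
\end{lemma}
\begin{proof}
We ignore loops.
Consider the network with a source, a sink, and two nodes $v^{-}, v^{+}$ for each vertex $v$.
Each arc $v^{-}v^{+}$ has capacity $1$ and cost $1$.
The remaining arcs have infinite capacity and cost $0$.
They go from $u^{+}$ to $v^{-}$ for each arc $uv$ of $D$,
from the source to $v^{-}$ for $v \in S$, and from $v^{+}$ to the sink for $v \in T$.
An integral flow corresponds to a linkage together with disjoint cycles,
and its cost is the number of vertices used.
Hence the shortest linkages are exactly the integral flows of minimum cost for their value.
We use three textbook facts about such a flow~\cite{AMO93}:
its residual network has no negative cycle;
augmenting it by one unit along a shortest residual source--sink path gives another such flow;
and its value is maximum if there is no residual source--sink path.

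\paragraph{The algorithm}
Let $d = \lceil 2/\eps \rceil$, $b = \lceil (n/k)^{1/d} \rceil$, and $s_{i} = 4kb^{i}$.
For $0 \le i \le d$, we design a procedure $\textsc{Link}_{i}(S,T)$ that outputs an optimal
$S$--$T$ linkage, provided that such a linkage has at most $k$ paths and at most $s_{i}$ vertices.
As $s_{d} \ge n$, the lemma is proved by $\textsc{Link}_{d}$.

The procedure starts from the empty linkage and performs shortest augmentations
(Algorithm~\ref{alg:link}).
Every linkage that it meets is shortest.
Such a linkage has at most $s_{i}$ vertices, because deleting paths from an optimal linkage
gives a linkage with any smaller number of paths.
Between two augmentations we keep only a short \emph{code}.
Decoding the code of a shortest linkage $P$ need not return $P$ itself.
It will return a subgraph $R$ of $D$ with the following property.
\begin{quote}
$(\ast)$ All indegrees and outdegrees in $R$ are at most $1$, and $|V(R)| = |V(P)|$.
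Moreover, $R$ and $P$ have the same vertices of indegree $0$
and the same vertices of outdegree $0$.
\end{quote}
Such an $R$ consists of an $S$--$T$ linkage with as many paths as $P$ and possibly some cycles.
If there were a cycle, this linkage would have fewer vertices than $P$.
So $R$ is a shortest linkage, and we may continue with $R$ in place of $P$.

\begin{algorithm}
  \caption{Outline of the procedure for Lemma~\ref{lem:linkage}.}
  \label{alg:link}
  \begin{algorithmic}[1]
    \Procedure{Link$_{i}$}{$S$, $T$}
      \State $C \coloneqq {}$the code of the empty linkage
      \While{the residual network of $\textsc{Decode}_{i}(C)$ has a source--sink path}
        \State Let $P$ be $\textsc{Decode}_{i}(C)$ augmented along a shortest such path.
          \Comment{an oracle}
        \State $C \coloneqq \textsc{Encode}_{i}(P)$
          \Comment{the old code is erased afterwards}
      \EndWhile
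      \State Output $\textsc{Decode}_{i}(C)$.
    \EndProcedure
  \end{algorithmic}
\end{algorithm}

First let $i = 0$.
Split $V(D)$ into $\Order((n/k) \log n)$ blocks of at most $\lceil k/\log n \rceil$ vertices.
The code of $P$ lists $V(P)$ and, for each vertex in it, the blocks that contain
its predecessor and its successor, if any.
To decode, we go through the ordered pairs $(A,A')$ of blocks.
Consider the vertices of $A$ with successor in $A'$ and the vertices of $A'$ with
predecessor in $A$. The arcs of $P$ form a bijection from the former set to the latter.
We find some such bijection among the arcs of $D$ by the ordinary augmenting path method,
using $\Order(k + \log n)$ bits, and output it.
This preserves the vertex set and all degrees, so $(\ast)$ holds.

Now let $i \ge 1$.
For a node $x$, let $\pi(x)$ be the minimum cost of a path that ends at $x$
in the residual network of $P$, starting anywhere.
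This is an integer between $-n$ and $0$, and Lemma~\ref{lem:distance} computes it.
Put $\alpha(v) = \pi(v^{-})$ and $\beta(v) = \pi(v^{+})$.
Every residual arc $xx'$ of cost $c$ satisfies $\pi(x') \le \pi(x) + c$. Therefore
\begin{align}
  \alpha(v) &\le \beta(u)
    && \text{for each arc $uv$ of $D$, with equality if $uv$ is in $P$,} \label{eq:arc}\\
  \beta(v) &\le \alpha(v) + 1 && \text{for } v \notin V(P), \label{eq:off}\\
  \beta(v) &\ge \alpha(v) + 1 && \text{for } v \in V(P). \label{eq:on}
\end{align}
Along each path of $P$, the intervals $[\alpha(v), \beta(v)]$ thus have positive length,
and each one begins where the previous one ends.

We choose thresholds $-n-\frac{1}{2} = \theta_{0} < \theta_{1} < \dots < \theta_{m} = \frac{1}{2}$
in $\mathbb{Z} + \frac{1}{2}$ and write $I_{j} = (\theta_{j-1}, \theta_{j})$.
Here $\theta_{j}$ is the smallest value for which at least $s_{i-1}/2$ vertices of $P$
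have $\alpha(v) \in I_{j}$, or $\frac{1}{2}$ if there is no such value.
Then $m \le 2b+1$.
Let $P_{j}$ be the subgraph of $P$ induced by the vertices whose intervals meet $I_{j}$.
Each path of $P$ contributes at most one subpath to $P_{j}$.
Let $S_{j}$ and $T_{j}$ be the sets of first and last vertices of these subpaths.
At most $k$ vertices of $P$ share a value of $\alpha$,
and at most $k$ have $\theta_{j-1}$ in their intervals. It follows that
\[
  |S_{j}| = |T_{j}| \le k, \qquad |V(P_{j})| \le s_{i-1}/2 + 2k \le s_{i-1}.
\]
The code of $P$ is the list $(S_{1},T_{1}),\dots,(S_{m},T_{m})$.
To decode, we output the union $R$ of the graphs $R_{j} = \textsc{Link}_{i-1}(S_{j},T_{j})$,
each computed in the whole of $D$.
These calls are legitimate because $P_{j}$ is an $S_{j}$--$T_{j}$ linkage with $|S_{j}|$ paths.

\begin{claim}
\label{clm:glue}
For any choice of optimal $S_{j}$--$T_{j}$ linkages $R_{j}$, their union $R$ satisfies $(\ast)$.
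\end{claim}
\begin{proof}[of Claim~\ref{clm:glue}]
Every vertex of $P$ lies in some $P_{j}$.
An arc $uv$ of $P$ lies in $P_{j}$ exactly when the integer $\beta(u) = \alpha(v)$ is in $I_{j}$,
so the graphs $P_{j}$ partition the arcs of $P$.
In particular, a vertex of $P_{j}$ outside $S_{j} \cup T_{j}$ has its whole interval in $I_{j}$
and belongs to no other $P_{j'}$.

Fix $j$, and let $\mathit{New}_{j} = V(R_{j}) \setminus V(P_{j})$
and $\mathit{Old}_{j} = V(P_{j}) \setminus V(R_{j})$.
Both $P_{j}$ and $R_{j}$ have $S_{j}$ as their set of first vertices and $T_{j}$ as their set
of last vertices. So neither $\mathit{New}_{j}$ nor $\mathit{Old}_{j}$ meets $S_{j} \cup T_{j}$.
Define
\[
  \kappa(x) = \min\{\max\{x, \theta_{j-1}\}, \theta_{j}\}, \qquad
  \ell(v) = \kappa(\beta(v)) - \kappa(\alpha(v)),
\]
and extend $\ell$ additively to vertex sets.
Since $\kappa$ is monotone, \eqref{eq:arc} shows that the sum of $\ell$ over any $s$--$t$ path
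in $D$ is at least $\kappa(\beta(t)) - \kappa(\alpha(s))$,
with equality for the paths of $P_{j}$.
Summing over the paths gives $\ell(V(R_{j})) \ge \ell(V(P_{j}))$,
that is, $\ell(\mathit{New}_{j}) \ge \ell(\mathit{Old}_{j})$.

A vertex $v \in \mathit{Old}_{j}$ has its interval in $I_{j}$,
so $\ell(v) \ge 1$ by \eqref{eq:on}.
Let $v \in \mathit{New}_{j}$.
If $v \in V(P)$, its interval misses $I_{j}$, and $\ell(v) = 0$.
Otherwise $\ell(v) \le 1$ by \eqref{eq:off},
and equality requires $\alpha(v), \beta(v) \in I_{j}$.
As $R_{j}$ is shortest, we obtain
\[
  |\mathit{New}_{j}| \ge \ell(\mathit{New}_{j}) \ge \ell(\mathit{Old}_{j})
  \ge |\mathit{Old}_{j}| \ge |\mathit{New}_{j}|.
\]
Equality holds throughout.
Hence $|\mathit{New}_{j}| = |\mathit{Old}_{j}|$,
and every $v \in \mathit{New}_{j}$ satisfies $v \notin V(P)$ and $\alpha(v) \in I_{j}$.

We can now account for all vertices.
A vertex of $\mathit{New}_{j}$ lies in $R_{j}$ only, where it has indegree and outdegree $1$.
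A vertex of $\mathit{Old}_{j}$ lies in $P_{j}$ only, and hence not in $R$.
Any other vertex of $P$ lies in $R_{j}$ exactly when it lies in $P_{j}$.
Its degrees in these two graphs agree, since they are determined by its membership
in $S_{j}$ and $T_{j}$. So it has the same indegree and outdegree in $R$ as in $P$.
This gives $(\ast)$.
\localqed
\end{proof}

\paragraph{Space consumption}
A set of at most $4k$ vertices takes $\Order(k \log(2n/k))$ bits if we write down the gaps
between consecutive elements in self-delimiting binary.
A code therefore takes $\Order(k \log(2n/k) + k \log\log n)$ bits for $i = 0$,
and $\Order(bk \log(2n/k)) = \Order(k^{1-\eps} n^{\eps})$ bits for $i \ge 1$.
At any moment, $\textsc{Link}_{i}$ holds at most two codes,
a constant number of runs of the algorithm of Lemma~\ref{lem:distance},
and one run of the decoder, which in turn has at most one active call of $\textsc{Link}_{i-1}$.
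Summing over the $d+1$ levels gives the stated bound.

\paragraph{Running time}
The loop of $\textsc{Link}_{i}$ is executed at most $k$ times.
Each execution nests a constant number of polynomial-time algorithms on top of the decoder.
The nesting does not grow from one execution to the next, since the new code is stored explicitly.
Thus $\textsc{Link}_{i}$ makes $n^{\Order(1)}$ steps and calls of $\textsc{Link}_{i-1}$,
with an exponent independent of $i$ and $\eps$. The total is $n^{\Order(d)}$.
\qed
\end{proof}

The second main lemma supplies the initial matching.
Its iteration is Sherman's area-convexity method~\cite{Sherman17},
with a regularizer and an alternating minimization modeled on those of
Jambulapati et al.~\cite{JST19}.
Assadi et al.~\cite{AJJST22} applied this method to matching with $\Order(n)$ words of memory.
Their number of rounds has a factor $\log n$, which we cannot afford in a recursion.
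It comes from an entropy over the possible partners of a vertex.
Taking the entropy over the possible \emph{blocks} of the partner lowers it to $\log\log n$.
(For graphs of small degree, recursive simulation of rounds is a standard tool~\cite{PR07};
see \cite{CR26} for recent bounds on bipartite matching in that setting.)
We give the full analysis, since our domain and regularizer differ from the earlier ones.
\begin{lemma}
\label{lem:approx}
A matching of $G$ with at least $\nu - \Order(n (\log\log n)^{3}/\log n)$ edges
can be computed in polynomial time with $\Order(n/\log^{2} n)$ bits of space.
\end{lemma}
\begin{proof}
Set $q = \lceil \log^{4} n \rceil$, $B = \lceil n/q \rceil$,
$\tau = \lceil \log n/(\log\log n)^{2} \rceil$, and $\delta = n/\log n$.
Split each of $U$ and $W$ into $q$ possibly empty blocks of at most $B$ vertices.
A \emph{cell} $c$ is a pair of blocks from different sides,
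and $E_{c}$ is the set of edges between them.
A \emph{slot} is a pair $(v,c)$ such that $v$ lies in one of the two blocks of $c$.
Each vertex has $q$ slots.

Let $X$ be the set of vectors $x \in \mathbb{R}_{\ge 0}^{E}$ whose sum over each $E_{c}$ is
at most $B$. It contains the incidence vector of every matching.
For $x \in X$, let $x_{v,c}$ be the sum of $x$ over the edges of $E_{c}$ at $v$.
We write $x(v) = \sum_{c} x_{v,c}$ and $|x| = \sum_{e} x_{e} = \frac{1}{2}\sum_{v} x(v)$.
For points $z = (x,y)$ and $z' = (x',y')$ of $Z = X \times [0,1]^{V}$, define
\begin{align*}
  L(x,y) &= |x| - \sum_{v} y_{v}\,(x(v) - 1), &
  g(z,z') &= L(x',y) - L(x,y'), \\
  r(z) &= 9 \sum_{(v,c)} \rho(x_{v,c} + 1/q,\; y_{v}), &
  \rho(s,u) &= s u^{2} + 6 s \ln(qs).
\end{align*}
The function $g$ is antisymmetric and affine in each argument, and $r \ge 0$.

We need two bounds on the convexity of $\rho$ on $(0,\infty) \times [0,1]$.
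Its second derivative at $(s,u)$ in a direction $(\xi,\eta)$ is
$6\xi^{2}/s + 4u\xi\eta + 2s\eta^{2} \ge 2\xi^{2}/s + s\eta^{2}$.
For $p = (s,u)$ and $p' = (s+\xi, u+\eta)$ in this domain, Taylor's formula gives
\[
  \Delta(p,p') \coloneqq \rho(p') - \rho(p) - \nabla\rho(p) \cdot (p'-p)
  \ge \int_{0}^{1} (1-t) \Bigl( \frac{2\xi^{2}}{s+t\xi} + (s+t\xi)\eta^{2} \Bigr)\, dt.
\]
Since $s + t\xi \ge (1-t)s$, we conclude that
\begin{equation}
  \Delta(p,p') \ge \frac{s\eta^{2}}{3} \ \text{ always}, \qquad
  \Delta(p,p') \ge \frac{\xi^{2}/s + s\eta^{2}}{3} \ \text{ if } s + \xi \le 3s.
  \label{eq:convex}
\end{equation}

\begin{claim}
\label{clm:area}
Any $z_{1}, z_{2}, z_{3} \in Z$ with mean $\bar{z}$ satisfy
\[
  2\bigl(g(z_{1},z_{2}) + g(z_{2},z_{3}) + g(z_{3},z_{1})\bigr)
  \le r(z_{1}) + r(z_{2}) + r(z_{3}) - 3r(\bar{z}).
\]
\end{claim}
\begin{proof}[of Claim~\ref{clm:area}]
For each slot $(v,c)$, associate with $z$ the point $p = (x_{v,c} + 1/q, y_{v})$,
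and likewise $p'$ with $z'$. Then
\[
  g(z,z') = \sum_{(v,c)} \det(p,p')
  + \Bigl(|x'| - 2\sum_{v} y'_{v}\Bigr) - \Bigl(|x| - 2\sum_{v} y_{v}\Bigr).
\]
The last two terms cancel in the cyclic sum, so we may argue slot by slot.
Let the three points of a slot be $p_{i} = \bar{p} + (\xi_{i},\eta_{i})$,
where $\bar{p} = (s,u)$ is their mean. Note that $s + \xi_{i} \le 3s$.
The slot contributes $9\sum_{i} \Delta(\bar{p},p_{i})$ to the right-hand side.
By \eqref{eq:convex}, its contribution to the left-hand side is
\[
  6(\xi_{1}\eta_{2} - \xi_{2}\eta_{1})
  \le 3 \sum_{i=1}^{2} (\xi_{i}^{2}/s + s\eta_{i}^{2})
  \le 9 \sum_{i=1}^{3} \Delta(\bar{p},p_{i}),
\]
as required.
\localqed
\end{proof}

\paragraph{The algorithm}
We first describe a fractional solution, leaving the use of memory for later.
Call a point a \emph{$\delta$-maximizer} of a function if its value is within $\delta$ of
the maximum over $Z$.
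Let $f_{0} = -r$. For $t = 0,\dots,\tau-1$, we take a $\delta$-maximizer $a_{t}$ of $f_{t}$,
then a $\delta$-maximizer $w_{t}$ of $f_{t} + 2g(a_{t},\cdot)$,
and set $f_{t+1} = f_{t} + g(w_{t},\cdot)$.
Let $\bar{w} = (\bar{x},\bar{y})$ be the mean of $w_{0},\dots,w_{\tau-1}$.

\begin{claim}
\label{clm:outer}
The value $\bar{\nu} \coloneqq |\bar{x}| - \sum_{v} [\bar{x}(v) - 1]^{+}$
is at least $\nu - \Order(n (\log\log n)^{3}/\log n)$.
\end{claim}
\begin{proof}[of Claim~\ref{clm:outer}]
Let $F_{t} = \max_{Z} f_{t}$ and $z \in Z$.
As $f_{t} + r$ is affine, Claim~\ref{clm:area} applied to $a_{t}, w_{t}, z$ gives
\[
  f_{t}(a_{t}) + f_{t}(w_{t}) + f_{t}(z) + 2g(a_{t},w_{t}) + 2g(w_{t},z) + 2g(z,a_{t}) \le 3F_{t}.
\]
We have $f_{t}(a_{t}) \ge F_{t} - \delta$ and
$f_{t}(w_{t}) + 2g(a_{t},w_{t}) \ge f_{t}(z) + 2g(a_{t},z) - \delta$.
Substituting these and using antisymmetry, we get $2f_{t+1}(z) \le 2F_{t} + 2\delta$.
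Since $F_{0} \le 0$, it follows that $F_{\tau} \le \tau\delta$.
In other words, $g(\bar{w},z) \le \delta + r(z)/\tau$ for every $z \in Z$.

Take $z = (x,y)$, where $x$ is a maximum matching and $y$ is the indicator of the vertices
with $\bar{x}(v) > 1$.
Then $g(\bar{w},z) = L(x,\bar{y}) - L(\bar{x},y) \ge \nu - \bar{\nu}$.
At most $n$ slots have $x_{v,c} = 1$, and each adds $\Order(\log q)$ to $r(z)$.
The other slots have $x_{v,c} = 0$, and each adds at most $9/q$.
Thus $\nu - \bar{\nu} \le \delta + \Order(n \log q/\tau)$.
\localqed
\end{proof}

To find $a_{t}$ or $w_{t}$, we must minimize within $\delta$ a convex function of the form
\[
  \varphi(x,y) = r(x,y) + \sum_{v} \bigl(\lambda_{v} x(v) + \mu_{v} y_{v}\bigr).
\]
Indeed, up to a constant, a term $-g((x',y'),\cdot)$ just adds $y'_{v} - \frac{1}{2}$
to $\lambda_{v}$ and $1 - x'(v)$ to $\mu_{v}$.
There are at most $\tau + 2$ such terms, and $|x| \le q^{2}B = \Order(qn)$ on $X$.
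Hence both $\sum_{v} |\mu_{v}|$ and $\max_{Z} |\varphi|$ are $\Order(qn \log n)$.
Let $N = n^{9}$. Starting from $y = 0$, we repeat the following \emph{round}.
\begin{enumerate}
  \item Choose $x \in X$ such that $\nabla_{x}\varphi(x,y) \cdot (x' - x) \ge -1$
  for all $x' \in X$.
  \item For each $v$, set $y_{v}$ to the minimizer of $9(x(v)+1)u^{2} + \mu_{v}u$
  over $u \in [0,1]$, rounded down to a multiple of $1/N$.
\end{enumerate}
Each step minimizes $\varphi$ over its own variable up to an error of $1$.
For Step~1 this follows from convexity.
For Step~2, the displayed quadratic is the part of $\varphi$ that depends on $y_{v}$,
and the rounding costs $\Order(qn \log n/N)$ in total.

\begin{claim}
\label{clm:inner}
For some $J = \Order(\log\log n)$ depending only on $n$,
the point reached after $J$ rounds minimizes $\varphi$ within $\delta$.
\end{claim}
\begin{proof}[of Claim~\ref{clm:inner}]
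Let $(x^{\circ},y^{\circ})$ be a minimizer.
Let $(x,y)$ be the point just after Step~1, and let
$\omega = \varphi(x,y) - \varphi(x^{\circ},y^{\circ})$ be its error.
Put $\eta = y^{\circ} - y$ and $A = 9\sum_{v} (x(v)+1)\eta_{v}^{2}$.
The condition of Step~1 and the first bound of \eqref{eq:convex} give
$-\omega \ge -1 + \nabla_{y}\varphi(x,y) \cdot \eta + A/3$. Therefore
\[
  \varphi(x, y + \eta/3)
  = \varphi(x,y) + \tfrac{1}{3}\nabla_{y}\varphi(x,y) \cdot \eta + A/9
  \le \varphi(x,y) + (1 - \omega)/3.
\]
So the error is at most $2\omega/3 + 3$, both after Step~2 and after the next Step~1.
The initial error is $\Order(qn \log n) = \Order(\delta \log^{6} n)$, and the claim follows.
\localqed
\end{proof}

Step~1 splits over the cells.
For fixed $y$, the part $\psi$ of $\varphi$ that depends on $E_{c}$ is the sum of
$9\rho(x_{v,c} + 1/q, y_{v}) + \lambda_{v} x_{v,c}$ over the vertices $v$ of the two blocks.
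Its domain is the simplex whose corners are $0$ and the unit vectors of $E_{c}$ scaled by $B$.
Each summand has second derivative at most $54q$ in $x_{v,c}$,
and $\sum_{v} |x'_{v,c} - x_{v,c}| \le 4B$ for $x, x'$ in the simplex.
Thus, for $\gamma \in [0,1]$,
\begin{equation}
  \psi(x + \gamma(x'-x)) \le \psi(x) + \gamma\,\nabla\psi(x) \cdot (x'-x) + n^{3}\gamma^{2}.
  \label{eq:smooth}
\end{equation}
We run the Frank--Wolfe method~\cite{FW56} from $x = 0$.
For $j = 1,\dots,N$, it scans $E_{c}$ for a corner $x'$ that minimizes
$\nabla\psi(x) \cdot x'$ within $n^{3}/N$, and replaces $x$ by $x + (x'-x)/j$.
By convexity and \eqref{eq:smooth}, the error $\omega_{j} = \psi(x) - \min\psi$ after $j$ steps
satisfies $\omega_{j} \le (1 - 1/j)\omega_{j-1} + 2n^{3}/j^{2}$.
Multiplying by $j$ and summing yields $\omega_{N} \le 2n^{3}(1 + \ln N)/N \le n^{-5}$.
Now \eqref{eq:smooth} with $\gamma = n^{-4}$ shows that the final $x$ has
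$\nabla\psi(x) \cdot (x'-x) \ge -2/n \ge -1/q^{2}$ for all $x'$.
Summing over the $q^{2}$ cells gives the condition of Step~1.

It remains to round $\bar{x}$.
Let $Q$ be the power of $2$ with $q \log n \le Q < 2q \log n$.
Give each slot $(v,c)$ the capacity
$\lfloor Q\bar{x}_{v,c}/\max\{1, \bar{x}(v)\} \rfloor$.
The capacities at $v$ sum to at most $Q$, and the vector $Q\bar{x}$ exceeds them by
at most $Q[\bar{x}(v) - 1]^{+} + q$ in total.
Decreasing $Q\bar{x}$ slot by slot, we obtain a nonnegative vector that respects all capacities
and has sum at least $Q\bar{\nu} - qn$.
In each cell, take a largest multiset of edges that respects the capacities,
and let $H_{0}$ be the union of these multisets.
By the integrality of maximum flows,
the multigraph $H_{0}$ has $|H_{0}| \ge Q\bar{\nu} - qn$ edges.
Its degrees are at most $Q$.

We halve the degrees $\log Q$ times by Euler partitions~\cite{Gabow76},
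cutting long trails as is done in distributed rounding~\cite{Fischer17}.
Suppose that $H_{i}$ has degrees at most $Q_{i} = Q/2^{i} \ge 2$.
At each vertex, pair up the incident edges in a fixed order, leaving at most one unpaired.
The pairs link the edges into open and closed trails,
and the closed ones have even length since $G$ is bipartite.
Let $\Lambda = Qq$.
We scan the edges of $H_{i}$ and put an edge into a set $K_{i}$ if it is the middle one
of $2\Lambda+1$ distinct consecutive edges of a trail, none of which is in $K_{i}$ yet.
The edges within $\lfloor \Lambda/2 \rfloor$ steps of different members of $K_{i}$ form
disjoint sets of size at least $\Lambda$, so $|K_{i}| \le |H_{i}|/\Lambda \le n/q$.
Deleting $K_{i}$ leaves trails of at most $2\Lambda$ edges.
From each of them we keep every second edge, taking the larger of the two classes
and breaking ties by the smallest edge. Call the result $H_{i+1}$.

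At most one edge of each pair survives, so $H_{i+1}$ has degrees at most $Q_{i+1}$.
Also $|H_{i+1}|/Q_{i+1} \ge |H_{i}|/Q_{i} - |K_{i}|/Q_{i}$.
Thus $H_{\log Q}$ is a matching with at least $\bar{\nu} - n/\log n - n/q$ edges.
By Claim~\ref{clm:outer} it has the required size, and we output it.

\paragraph{Space consumption}
The computation of all $a_{t}$ and $w_{t}$ takes
$R = 2\tau J = \Order(\log n/\log\log n)$ rounds.
Let the \emph{record} of a vertex $v$ between two rounds consist of $y_{v}$ and the coefficients
$\lambda_{v}, \mu_{v}$, both for $-f_{t}$ and for the function currently being minimized.

In a cell, the gradient of $\psi$ depends only on the records of the two blocks and on the sums
$x_{v,c}$. So the Frank--Wolfe method never has to store $x$ itself.
After step $j$ it keeps only the integers $j x_{v,c}$,
and it evaluates gradients to $\Order(\log n)$ bits.
This takes $\Order(B \log n)$ bits.
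All entries of the records are polynomially bounded multiples of $1/(2N)$,
so a record takes $\Order(\log n)$ bits.

The record of $v$ after a round is determined by its previous record and $x(v)$.
We therefore compute the records of one block after round $j \ge 1$ recursively.
We first obtain the records of this block after round $j-1$.
Then, for each of the $q$ blocks on the other side in turn, we obtain its records after
round $j-1$, run the Frank--Wolfe method in the cell,
and add the resulting $x_{v,c}$ to a running sum for $x(v)$.
The recursion has depth at most $R$ and needs
$\Order(RB \log n) = \Order(n/\log^{2} n)$ bits.
It gives us the sums $x_{v,c}$ of every round, and hence an oracle for the capacities.

The part of $H_{0}$ in a cell is found by at most $QB$ unit augmentations.
After each one, we shift multiplicities around the cycles of the support,
alternately up and down, until the support is a forest.
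This preserves the degrees, and $\Order(B \log n)$ bits suffice.
The sets $K_{i}$ are computed in order and stored,
which takes $\Order((n/q) \log n \log Q)$ bits.
To list the edges of $H_{i+1}$ at a vertex, we follow the short trails through it,
listing the edges of $H_{i}$ at $\Order(Q\Lambda)$ vertices.
This second recursion adds only polylogarithmic space.

\paragraph{Running time}
The recursion for the records has $\Order((q+1)^{R}) = n^{\Order(1)}$ nodes,
each of which takes polynomial time.
The edges of $H_{0}$ at a vertex can thus be listed in polynomial time.
The recursion for $H_{i}$ has
$(Q\Lambda)^{\Order(\log Q)} = 2^{\Order((\log\log n)^{2})}$ nodes.
It is invoked polynomially many times to build the sets $K_{i}$ and the output.
\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Let $M$ be the matching of Lemma~\ref{lem:approx}.
That lemma gives a number $k = \Theta(n (\log\log n)^{3}/\log n)$ with $\nu - |M| \le k \le n$.
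Rerunning its algorithm provides an oracle for the directed graph and the sets $S$ and $T$
of Observation~\ref{obs:augment}.
We apply Lemma~\ref{lem:linkage} with $\eps/2$ to this oracle,
and output the edges that belong to exactly one of $M$ and the resulting linkage.
They form a maximum matching. The time is $n^{\Order(1/\eps)}$, and the space is
\[
  \Order\bigl(k^{1-\eps/2} n^{\eps/2} + k \log\log n + \sigma(n) + n/\log^{2} n\bigr)
  = \Order(n/\log^{1-\eps} n)
\]
bits.
\qed
\end{proof}

\section{Concluding Remarks}

We have shown that $\Order(n/\log^{1-\eps} n)$ bits are enough to find a maximum bipartite
matching in polynomial time. We made no attempt to reduce the degree of the polynomial.
We do not know whether the reachability bound $n/2^{\Omega(\sqrt{\log n})}$ can be attained.
By Lemma~\ref{lem:linkage}, it would suffice to find, in that space and in polynomial time,
a matching within $n/2^{\Omega(\sqrt{\log n})}$ edges of the maximum.
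Non-bipartite graphs also remain open.

The bounds of Theorem~\ref{thm:main} carry over to some related problems.
By K\H{o}nig's theorem, a minimum vertex cover and a maximum independent set of a bipartite graph
are obtained from a maximum matching by reachability queries,
which Lemma~\ref{lem:distance} answers.
Next, let $S$ and $T$ be disjoint vertex sets in a directed graph $D$.
Form the bipartite graph with a vertex $v^{+}$ for each $v \notin T$ and a vertex $v^{-}$
for each $v \notin S$, in which $u^{+}$ and $v^{-}$ are adjacent if $u = v$ or $uv$ is an arc.
As is well known, its maximum matchings have size $|V(D) \setminus (S \cup T)|$ plus
the maximum number of vertex-disjoint $S$--$T$ paths.
This number, which is also the size of a minimum $S$--$T$ vertex separator,
can thus be computed in polynomial time with $\Order(n/\log^{1-\eps} n)$ bits,
however large it is.

\begin{thebibliography}{99}

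\bibitem{AM25}
A.~Agarwala and I.~Mertz.
Bipartite matching is in catalytic logspace. arXiv:2504.09991, 2025.

\bibitem{AMO93}
R.~K. Ahuja, T.~L. Magnanti, and J.~B. Orlin.
\emph{Network Flows: Theory, Algorithms, and Applications}. Prentice Hall, 1993.

\bibitem{AJJST22}
S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian.
Semi-streaming bipartite matching in fewer passes and optimal space.
In \emph{SODA}, 2022. arXiv:2011.03495.

\bibitem{BBRS98}
G.~Barnes, J.~F. Buss, W.~L. Ruzzo, and B.~Schieber.
A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity.
\emph{SIAM J. Comput.}, 27(5):1273--1282, 1998.

\bibitem{CT15}
D.~Chakraborty and R.~Tewari.
Simultaneous time-space upper bounds for certain problems in planar graphs.
arXiv:1502.02135, 2015.

\bibitem{CDKMS26}
S.~Chakraborty, S.~Datta, A.~Kusre, P.~Mukhopadhyay, and A.~Sinhababu.
Maximum matching and related problems in catalytic logspace. arXiv:2604.24275, 2026.

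\bibitem{CDS26}
S.~Chakraborty, S.~Datta, and K.~Shandilya.
Catalytic space-efficient algorithms for distance and determinant. arXiv:2610.41723, 2026.

\bibitem{CGGRT26}
A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf.
Bipartite matching is in NC. Preprint, 2026.

\bibitem{CR26}
E.~Cohen and M.~Roghani.
Optimal LCA and sublinear estimation for bipartite matching in
$\Delta^{O(1/\varepsilon)}$ queries. arXiv:2611.06024, 2026.

\bibitem{Fischer17}
M.~Fischer.
Improved deterministic distributed matching via rounding. In \emph{DISC}, 2017.

\bibitem{FW56}
M.~Frank and P.~Wolfe.
An algorithm for quadratic programming. \emph{Naval Res. Logist. Quart.}, 3:95--110, 1956.

\bibitem{Gabow76}
H.~N. Gabow.
Using Euler partitions to edge color bipartite multigraphs.
\emph{Int. J. Comput. Inform. Sci.}, 5:345--355, 1976.

\bibitem{Hirschberg75}
D.~S. Hirschberg.
A linear space algorithm for computing maximal common subsequences.
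\emph{Commun. ACM}, 18(6):341--343, 1975.

\bibitem{HK73}
J.~E. Hopcroft and R.~M. Karp.
An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs.
\emph{SIAM J. Comput.}, 2(4):225--231, 1973.

\bibitem{JST19}
A.~Jambulapati, A.~Sidford, and K.~Tian.
A direct $\tilde{O}(1/\epsilon)$ iteration parallel algorithm for optimal transport.
In \emph{NeurIPS}, 2019.

\bibitem{KMS19}
F.~Kammer, J.~Meintrup, and A.~Sajenko.
Space-efficient vertex separators for treewidth. arXiv:1907.00676, 2019.

\bibitem{KHO21}
M.~Kiyomi, T.~Horiyama, and Y.~Otachi.
Longest common subsequence in sublinear space.
\emph{Inform. Process. Lett.}, 168:106084, 2021. arXiv:2009.08588.

\bibitem{LP86}
L.~Lov\'asz and M.~D. Plummer.
\emph{Matching Theory}. North-Holland, 1986.

\bibitem{PR07}
M.~Parnas and D.~Ron.
Approximating the minimum vertex cover in sublinear time and a connection to
distributed algorithms. \emph{Theoret. Comput. Sci.}, 381:183--196, 2007.

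\bibitem{Savitch70}
W.~J. Savitch.
Relationships between nondeterministic and deterministic tape complexities.
\emph{J. Comput. System Sci.}, 4(2):177--192, 1970.

\bibitem{Sherman17}
J.~Sherman.
Area-convexity, $\ell_{\infty}$ regularization, and undirected multicommodity flow.
In \emph{STOC}, 2017.

\bibitem{Zwick02}
U.~Zwick.
All pairs shortest paths using bridging sets and rectangular matrix multiplication.
\emph{J. ACM}, 49(3):289--317, 2002.

\end{thebibliography}

\end{document}
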